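\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{lemma*}{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\shHom}{\underline{\mathrm{Hom}}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Brane}{\mathrm{Brane}}
\newcommand{\mumon}{\mu\mathrm{mon}}
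\newcommand{\proj}{\mathrm{proj}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tM}{\widetilde{M}}

\begin{document}

\title{Dehn twists and the Bott--Samelson theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least two. The compactly supported symplectomorphisms of $T^*M$ act on sheaves on $M$. We show that this action is trivial unless $\pi_1(M)$ is finite and the universal cover of $M$ has the integral cohomology ring of a compact rank one symmetric space, and that its image is always trivial or infinite cyclic. The proof is an analysis of the sheaf of spectra attached to a Lagrangian disc that agrees with a cotangent fiber at infinity. It also constrains the homotopy class of such a disc.
\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with a converse to the following result of \cite{Seidel-graded}.

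\begin{theorem*}[Seidel]
Let $M$ be a compact rank one symmetric space of dimension at least two. The periodic geodesic flow of $M$ gives rise to a compactly supported symplectomorphism of $T^*M$, the Dehn twist, which has infinite order in $\pi_0\Symp_c(T^*M)$.
\end{theorem*}

The twist is detected by its effect on Lagrangian branes. Can the cotangent bundle of another closed manifold, such as a torus, a product of spheres or a hyperbolic manifold, have a compactly supported symplectomorphism that acts nontrivially on branes? Can the cotangent bundle of a sphere have one that does not act as a power of the twist? We answer both questions in all dimensions, with branes represented by sheaves. Our main tool is Jin and Treumann's quantization of noncompact exact Lagrangians \cite{JT}.

Throughout, $M$ is a closed connected manifold of dimension $n \geq 2$, and $\tM$ is its universal cover. We make no assumption on orientability or on the fundamental group.

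\subsection{Bott--Samelson manifolds}
\label{intro:BS}
We call $M$ a \emph{Bott--Samelson manifold} if $\pi_1(M)$ is finite and
\[
H^*(\tM;\bZ) \cong \bZ[u]/u^{m+1}, \qquad \deg u = d, \quad n = md.
\]
This is the conclusion of the Bott--Samelson theorem for a manifold whose geodesics are all closed \cite[Ch.~7]{Besse}. Such a ring is the cohomology ring of a sphere, or of a complex, quaternionic or octonionic projective space. If $n$ is odd, it forces $\tM$ to be a homotopy sphere. The \emph{period} of a Bott--Samelson manifold is
\[
\varpi = n-1 \quad \text{if } m = 1, \qquad\qquad \varpi = n+d-2 \quad \text{if } m \geq 2.
\]

\subsection{The kernel of a symplectomorphism}
The graph of $\varphi \in \Symp_c(T^*M)$ is an exact Lagrangian in $T^*(M \times M)$ that agrees at infinity with the conormal bundle of the diagonal. Its quantization is a sheaf $K_\varphi$ on $M \times M$, which we regard as the kernel of an endofunctor of $\Sh(M)$. We use $\bF_2$ coefficients for $K_\varphi$, so that no choices enter its definition (\S\ref{sec:kernels}). Other coefficients are discussed in \S\ref{intro:coefficients}.

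\begin{thmA}
The assignment $\varphi \mapsto K_\varphi$ is a homomorphism from $\pi_0\Symp_c(T^*M)$ to the group of invertible kernels. There is a homomorphism
\[
s:\pi_0 \Symp_c(T^*M) \to \bZ
\]
with the following properties.
\begin{enumerate}
\item $K_\varphi \cong K_\psi$ if and only if $s(\varphi) = s(\psi)$. In particular, $K_\varphi$ is the identity kernel if and only if $s(\varphi) = 0$.
\item If $M$ is not a Bott--Samelson manifold, then $s = 0$. Thus every compactly supported symplectomorphism acts as the identity on $\Sh(M)$.
\item If $M$ is a Bott--Samelson manifold, then $s$ takes values in $\varpi \bZ$. If $M$ is $S^n$ or $\bR P^n$, the Dehn twist has $s = \pm \varpi$, so every $\varphi$ acts as a unique power of the twist.
\end{enumerate}
\end{thmA}

The circle has to be excluded, because of the Dehn twist of the annulus.

\subsection{Discs}
\label{intro:discs}
A \emph{nearby fiber} at $x \in M$ is a properly embedded Lagrangian $D \subset T^*M$, diffeomorphic to $\bR^n$, that agrees with $T^*_xM$ outside a compact set. An example is $\varphi(T^*_xM)$. Since $D$ is contractible it has no brane obstruction, even over the sphere spectrum $\bS$. So it determines a sheaf of spectra $F_D$ on $M$, which we normalize to have microlocal stalk $\bS$ at $x$. The sheaf of $T^*_x M$ itself is the skyscraper $\bS_x$.

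\begin{thmB}
Let $D$ be a nearby fiber at $x$. Then $\Gamma(M,F_D \otimes \bZ) \cong \bZ[-s]$ for some integer $s = s(D)$.
\begin{enumerate}
\item If $s = 0$, then $F_D \cong \bS_x$.
\item If $s \neq 0$, then $M$ is a Bott--Samelson manifold and $\varpi$ divides $s$.
\end{enumerate}
\end{thmB}

The homomorphism of Theorem A is $s(\varphi) = s(\varphi(T^*_xM))$.

\subsection{Coefficients and homotopy classes}
\label{intro:coefficients}
Because Theorem B holds over $\bS$, the triviality in Theorem A is not special to $\bF_2$. If $s(\varphi) = 0$, then the kernel of any rank one brane on the graph of $\varphi$, over any commutative ring spectrum, is an invertible local system on the diagonal (\S\ref{sec:proofA}).

Spectra also give a purely topological consequence. The projection $D \to M$ of a nearby fiber is constant outside a compact set, so it defines a class $\delta(D) \in \pi_n(M,x)$.

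\begin{corC}
If $s(D) = 0$, which is automatic when $M$ is not a Bott--Samelson manifold, then the adjoint $S^{n-1} \to \Omega M$ of $\delta(D)$ is stably null-homotopic. In particular $\delta(D)$ has finite order and is stably trivial.
\end{corC}

For example, take the Lie group $M = S^3 \times S^3$. Its sixth homotopy group is $\bZ/12 \oplus \bZ/12$, which injects into stable homotopy \cite{Toda}. So $\delta(D) = 0$ for every nearby fiber. Each $\alpha \in \pi_6(M)$ defines a compactly supported diffeomorphism
\[
(g,v) \mapsto (\alpha(v)g,v)
\]
of $T^*M = M \times \bR^6$, and for $\alpha \neq 0$ this is not homotopic with compact support to a symplectomorphism. The group $H_5(\Omega M;\bZ)$ is zero, so these classes are invisible in the ordinary homology of the loop space.

\subsection{Loops of contactomorphisms}
Guillermou, Kashiwara and Schapira \cite{GKS} attach a kernel on $M \times M$ to each contact isotopy of the cosphere bundle $S^*M$. In general it depends on the path and not just on the endpoint. The argument for Theorem B shows when this dependence can occur.

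\begin{corD}
If $M$ is not a Bott--Samelson manifold, the kernel over $\bF_2$ of a contact isotopy of $S^*M$ depends only on its endpoint. Thus the identity component of the contactomorphism group itself acts on $\Sh(M;\bF_2)$, up to isomorphism of functors.
\end{corD}

\subsection{The mechanism}
The sheaf of a nearby fiber has finite rank, is locally constant away from $x$, and has only scalar endomorphisms. The construction of \cite{JT} can be carried out on the universal cover, where it produces a sheaf with compact support. When $\pi_1(M)$ is infinite, such a sheaf has to be a skyscraper.

When $M$ is simply connected, the condition on endomorphisms forces the sheaf to be an extension of a skyscraper and a local system $\cV$. If $\cV \neq 0$, it also forces $H^*(M;\cV)$ to be two-dimensional. The Betti numbers of $\Omega M$ are then eventually periodic, and a theorem of McCleary finishes the proof.

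\subsection{Precedents}
The passage from noncompact exact Lagrangians to constructible sheaves is due to Nadler and Zaslow \cite{NZ}. We use the version of Jin and Treumann \cite{JT}, which builds on work of Guillermou \cite{Guillermou} and Tamarkin. It goes through a sheaf on $M \times \bR$, and it allows spectra and branes of infinite rank. We use all three of these features.

In dimension two, holomorphic curves determine the whole group $\Symp_c(T^*M)$ for the sphere \cite{Seidel-S2} and the torus \cite{Wendl}. In higher dimensions, the closest result known to us is due to Abouzaid and Smith \cite{AS}. They show that the algebraic twist in a homology sphere is typically not induced by a compactly supported symplectomorphism, and they constrain exact fillings of a cosphere fiber. Inspecting the extreme degrees of a complex, as we do in \S\ref{sec:point}, is a technique used there and in \cite{FSS,Nadler}. Twists along spherical space forms are studied in \cite{MW}.

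The Bott--Samelson theorem was extended to Reeb flows by Frauenfelder, Labrousse and Schlenk \cite{FLS}, and to positive Legendrian isotopies by Dahinden \cite{Dahinden}. We take from these papers the idea of concluding with McCleary's theorem. They use positivity to relate the dynamics to the loop space. A general symplectomorphism or loop of contactomorphisms has no such property.

Homotopical rigidity of nearby fibers was proved by Ekholm and Smith \cite{ES} in $T^*\bR^n$, and by Asplund, Deshmukh and Pieloch \cite{ADP} for nearby cocores. Their discs are assumed to avoid another fiber or cocore. Corollary C has no such assumption.

\subsection{Questions}

\subsubsection{The kernel of $s$}
We do not claim that a symplectomorphism with $s = 0$ is isotopic to the identity. Twists with exotic parametrizations \cite{DRE} show that this is too much to expect in general, as does the counterexample to the nearby Lagrangian conjecture in \cite{OpenAI}. Is $\delta(\varphi(T_x^*M))$ at least always zero when $s(\varphi) = 0$?

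\subsubsection{Fake projective spaces}
Theorem A gives a necessary condition on $M$ and an upper bound for the image of $s$. Which Bott--Samelson manifolds have $s \neq 0$? Must the universal cover of such a manifold be homotopy equivalent to a symmetric space?

\section{Sheaves with one singular point}
\label{sec:point}

This section contains no symplectic geometry. We grade cohomologically, and $\Hom$ and $\Gamma$ are derived. A \emph{local system} is a locally constant complex. Over a field, it has \emph{finite rank} if the total cohomology of its stalk is finite-dimensional.

\subsection{The microlocal stalk}
\label{sec:microstalk}
Let $i:\{x\} \to M$ be the inclusion of a point, and let $F$ be a sheaf that is locally constant on $M - x$. Write $V$ for its stalk at a point near $x$. Choose coordinates at $x$ and a nonzero linear function $\xi$. The microlocal stalk of $F$ is $W = \Gamma_{\{\xi \geq 0\}}(F)_x$. There are exact triangles
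\begin{equation}
\label{eq:canvar}
W \to i^*F \to V \to, \qquad\qquad i^!F \to W \to V[1-n] \to .
\end{equation}
Their third terms are the sections of $F$ over an open hemisphere of a small sphere around $x$, and the sections supported on the complementary closed hemisphere. Since $n \geq 2$, the isomorphism type of $W$ is independent of $\xi$, and $W = 0$ if and only if $F$ is locally constant.

Let $\bk$ be a field. We call a sheaf $F$ of $\bk$-modules \emph{fiber-like} if it is locally constant on $M - x$ and
\[
\dim V < \infty, \qquad W \cong \bk, \qquad \Hom(F,F) \cong \bk.
\]
Until \S\ref{sec:integral} we assume that $M$ is simply connected. Then $M - x$ is simply connected too.

\subsection{Extreme degrees}
\label{sec:extreme}
We say that a nonzero finite-dimensional graded vector space \emph{spans} $[a,b]$ if $a$ and $b$ are its lowest and highest nonzero degrees.

\begin{lemma*}
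Let $\cV$ be a local system on $M$ whose stalk $V$ spans $[a,b]$. Let $G$ be a sheaf such that $\Gamma(M,G)$ spans $[\alpha,\beta]$. Then $\Hom(\cV,G)$ spans $[\alpha - b,\beta - a]$. If $\alpha = \beta$, its dimension is $\dim V \cdot \dim \Gamma(M,G)$.
\end{lemma*}

\begin{proof}
The cohomology sheaves of $\cV$ are constant. So the truncation filtration gives a spectral sequence with terms $\Hom(V^j,H^q(M;G))$, which contribute to degree $q - j$. Its differentials go from $(j,q)$ to $(j+r-1,q+r)$ with $r \geq 2$, and therefore increase both indices. No nonzero differential enters or leaves the corners $(b,\alpha)$ and $(a,\beta)$. If $\alpha = \beta$, all the differentials vanish.
\end{proof}

The same spectral sequence shows that $\Hom(\cV,G) = 0$ if $\Gamma(M,G) = 0$. Applying the lemma to $\Hom(\cV^\vee,\bk_M)$, we see that $\Gamma(M,\cV)$ spans $[a,b+n]$.

\subsection{Fiber-like sheaves are extensions}
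\label{sec:onesided}

\begin{lemma*}
If $F$ is fiber-like, there is a local system $\cV$ of finite rank on $M$ and an exact triangle of one of the two forms
\[
\bk_x \to F \to \cV \to, \qquad\qquad \cV \to F \to \bk_x \to .
\]
\end{lemma*}

\begin{proof}
Suppose that $i^!F \to W$ is nonzero. A lift of the generator of $W$ to $H^0(i^!F)$ is a map $\bk_x \to F$ that is an isomorphism on microlocal stalks. Its cone is a local system, and we have the first triangle. Similarly, if $W \to i^*F$ is nonzero, a left inverse gives a map $F \to \bk_x$ whose fiber is a local system.

It remains to rule out that both maps vanish. If they do, then by \eqref{eq:canvar} the maps $V^{-1} \to W$ and $W \to V^{1-n}$ are both nonzero. When $n = 2$, their composite is a nonzero endomorphism of $V^{-1}$. Up to sign this endomorphism is the identity minus the monodromy around $x$. That monodromy is trivial, which is a contradiction.

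So let $n \geq 3$, and let $V$ span $[a,b]$. We know that
\begin{equation}
\label{eq:ab}
a \leq 1-n, \qquad b \geq -1.
\end{equation}
By the first triangle in \eqref{eq:canvar}, the sheaf $\cH^j(F)$ is constant for $j \neq -1$, and there is an exact sequence
\[
0 \to \cH^{-1}(F) \to (V^{-1})_M \to \bk_x \to 0.
\]
Thus $F$ is an iterated extension of $\bk_x$ and of sheaves $\bk_M[-j]$ with $a \leq j \leq b$. The stalks at $x$ of
\[
\shHom(\bk_M[-j],\bk_M[-j']), \quad \shHom(\bk_M[-j],\bk_x), \quad \shHom(\bk_x,\bk_M[-j]), \quad \shHom(\bk_x,\bk_x)
\]
lie in degrees $j'-j$, $-j$, $j+n$ and $0$ respectively. By \eqref{eq:ab}, all of these are at most $b - a + 1$. Hence the stalk at $x$ of $E = \shHom(F,F)$ vanishes in degrees above $b-a+1$.

On $M - x$, the top cohomology sheaf of $E$ is in degree $b-a$, and it is constant with fiber $\Hom(V^a,V^b)$. Therefore
\[
H_c^{b-a+n}(M-x;E) = \Hom(V^a,V^b) \neq 0.
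\]
Since $n \geq 3$, the stalk $E_x$ vanishes in degree $b-a+n-1$, so this group injects into $H^{b-a+n}(M;E)$. This contradicts $\Hom(F,F) \cong \bk$.
\end{proof}

\begin{prop}
\label{prop:field}
Let $M$ be simply connected and let $F$ be fiber-like over a field $\bk$. Then $\Gamma(M,F) \cong \bk[-s]$ for some integer $s$. If $s = 0$, then $F \cong \bk_x$. If $s \neq 0$, then the Betti numbers $b_j = \dim H^j(\Omega M;\bk)$ satisfy
\[
b_j = b_{j - |s|} \ \text{ for } j \gg 0, \qquad\qquad b_0 + \cdots + b_{|s|-1} \leq \dim V.
\]
\end{prop}

\begin{proof}
Let $\cV$ be as in \S\ref{sec:onesided}. Its stalk is $V$. If $\cV = 0$, then $F \cong \bk_x$ and $s = 0$. So suppose that $V$ spans $[a,b]$. Verdier duality preserves fiber-like sheaves, exchanges the two triangles of \S\ref{sec:onesided}, and dualizes $\Gamma(M,F)$. We may therefore assume that we have a triangle
\[
\bk_x \xrightarrow{\iota} F \to \cV \to .
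\]

\emph{Global sections.} Both of the maps
\[
\Hom(F,F) \to \Hom(\bk_x,F) \leftarrow \Hom(\bk_x,\bk_x)
\]
have source $\bk$, and both send $1$ to $\iota$. So their cones are isomorphic. The first cone is $\Hom(\cV,F)[1]$, and the second is $\Hom(\bk_x,\cV) \cong V[-n]$. Thus
\[
\Hom(\cV,F) \cong V[-n-1].
\]
In particular $\Gamma(M,F) \neq 0$, and we let it span $[\alpha,\beta]$. By \S\ref{sec:extreme}, the intervals $[\alpha-b,\beta-a]$ and $[a+n+1,b+n+1]$ coincide. Comparing their lengths gives $\alpha = \beta$. Comparing dimensions then gives $\dim \Gamma(M,F) = 1$. Put $s = \alpha$.

\emph{The sign of $s$.} Let $B = \Gamma(M,\cV)$. There is a triangle
\begin{equation}
\label{eq:B}
\bk[-s] \to B \to \bk[1] \to,
\end{equation}
so $\dim B \leq 2$. But $B$ spans $[a,b+n]$. Hence $B$ is two-dimensional, the map $B \to \bk[1]$ is nonzero, and $\{s,-1\} = \{a,b+n\}$. The map $B \to \bk[1]$ is induced by $\cV \to \bk_x[1]$, so it factors through the stalk $V$. Consequently $-1 \leq b$. It follows that $a = -1$ and $s = b+n \geq n-1 > 0$.

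\emph{The loop space.} We may regard \eqref{eq:B} as a triangle of modules over $A = C^*(M;\bk)$. As $A$ is simply connected, an $A$-module with one-dimensional cohomology is a shift of the augmentation module $\bk$. We have $B \otimes_A \bk \cong V$, because the natural map is an isomorphism for the constant sheaf, and $\cV$ is a finite iterated extension of shifts of the constant sheaf. By the Eilenberg--Moore theorem, $\bk \otimes_A \bk \cong C^*(\Omega M;\bk)$. Tensoring \eqref{eq:B} with $\bk$ over $A$ therefore gives a long exact sequence
\[
\cdots \to V^{j-1} \to H^j(\Omega M;\bk) \to H^{j-s}(\Omega M;\bk) \to V^j \to \cdots.
\]
The middle map is an isomorphism for $j \gg 0$, and it is zero for $j < s$. This proves both assertions about the $b_j$.
\end{proof}

\subsection{Integer coefficients and the fundamental group}
\label{sec:integral}
We now drop the assumption that $M$ is simply connected. We will use the following theorem of McCleary \cite{McCleary}. If $X$ is a simply connected finite complex and the Betti numbers of $\Omega X$ over $\bF_p$ are bounded, then the algebra $H^*(X;\bF_p)$ is generated by one element.

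\begin{prop}
\label{prop:integral}
Let $G$ be a compactly supported sheaf of $\bZ$-modules on $\tM$. Suppose that $G$ is locally constant away from a point $\tilde x$, has perfect stalks, and has microlocal stalk $\bZ$. Suppose also that $\Hom(G \otimes \bk,G \otimes \bk) \cong \bk$ for every field $\bk$. Then $\Gamma(\tM,G) \cong \bZ[-s]$ for some $s$.
\begin{enumerate}
\item If $s = 0$, then $G \cong \bZ_{\tilde x}$.
\item If $s \neq 0$, then $M$ is a Bott--Samelson manifold and $\varpi$ divides $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\pi_1(M)$ is infinite. The space $\tM - \tilde x$ is connected, and $G$ vanishes outside a compact subset of $\tM$. So $G$ vanishes on $\tM - \tilde x$. Thus $G \cong \bZ_{\tilde x}$ and $s = 0$.

Suppose that $\pi_1(M)$ is finite. Then Proposition \ref{prop:field} applies to $G \otimes \bk$ on $\tM$, for every field $\bk$. The perfect complex $\Gamma(\tM,G)$ becomes one-dimensional over every $\bF_p$, so it is $\bZ[-s]$. In particular the integer $s$ of Proposition \ref{prop:field} is the same for all fields.

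If $s = 0$, the generic stalk of $G$ is a perfect complex that vanishes modulo every prime. It is therefore zero, and $G \cong \bZ_{\tilde x}$.

If $s \neq 0$, McCleary's theorem shows that $H^*(\tM;\bF_p)$ is generated by one element for every $p$. The generator has degree at least two, so no two consecutive cohomology groups are nonzero. By universal coefficients, $H^*(\tM;\bZ)$ is torsion-free. It is therefore $\bZ$ in degrees $0,d,\ldots,md$ for some $d$ and $m$, and zero otherwise. If $u$ generates $H^d$, then $u^j$ is nonzero modulo every prime for $j \leq m$, so it generates $H^{jd}$. Thus $M$ is a Bott--Samelson manifold.

The minimal model of $\tM$ shows that the rational Poincar\'e series of $\Omega \tM$ is
\[
\frac{1}{1-t^{\varpi}} \quad \text{if } m = 1, \qquad\qquad \frac{1+t^{d-1}}{1-t^{\varpi}} \quad \text{if } m \geq 2.
\]
Its coefficients are eventually periodic with period $|s|$. In the first case this says that $\varpi$ divides $s$. In the second case it says that the set $\{0,d-1\} \subset \bZ/\varpi$ is invariant under translation by $s$. Since $0 < 2(d-1) < \varpi$, we again find that $\varpi$ divides $s$.
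\end{proof}

\section{Wavefronts, discs and kernels}
\label{sec:wavefronts}

\subsection{Lagrangians with a horn}
\label{sec:JT}
Fix a Riemannian metric on $M$. We work over a manifold $N$, with a compact submanifold $Z \subset N$ and a function $\rho$ that vanishes on $Z$. There are two cases:
\begin{itemize}
\item $N$ is $M$ or $\tM$, the submanifold $Z$ is a point, and $\rho$ is the distance to that point;
\item $N = M \times M$, the submanifold $Z$ is the diagonal $\Delta$, and $\rho(y,x) = \dist(y,x)$.
\end{itemize}
Let $L \subset T^*N$ be a connected, properly embedded, exact Lagrangian. We say that $L$ \emph{has a horn} along $Z$ if, outside a compact set, it is the graph of $d(-c/\rho)$ over $\{0 < \rho < \epsilon\}$, for some constants $c,\epsilon > 0$. We take the primitive $f_L$ of the canonical form on $L$ that equals $-c/\rho$ on this end.

The wavefront of $L$ is its image in $N \times \bR$ under the projection and $f_L$. For $t \ll 0$ the wavefront is the smooth hypersurface $\{\rho = c/|t|\}$, which we call the horn. Its \emph{inside} is the region $\{\rho < c/|t|\}$.

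Let $\bk$ be a commutative ring spectrum. Write $\Sh^0_L(N \times \bR;\bk)$ for the category of sheaves that vanish for $t \gg 0$ and whose singular support lies in the union of the zero section and
\[
\{(q,f_L(q,\xi);-\tau \xi,\tau) \mid (q,\xi) \in L,\ \tau < 0\}.
\]
Let $\proj:N \times \bR \to N$ be the projection. The following is contained in \cite[\S\S 3.11, 3.18, 3.19]{JT}.

\begin{theorem*}[Jin--Treumann]
There is a locally constant sheaf of categories $\Brane_L$ on $L$, whose fiber is the category of $\bk$-modules, with the following properties.
\begin{enumerate}
\item Microlocal monodromy is an equivalence
\[
\mumon:\Sh^0_L(N \times \bR;\bk) \to \Gamma(L,\Brane_L).
\]
\item The functor $\proj_*:\Sh^0_L(N \times \bR;\bk) \to \Sh(N;\bk)$ is fully faithful.
\item These functors are invariant under compactly supported Hamiltonian isotopies of $L$.
\end{enumerate}
\end{theorem*}

Let us check the hypotheses of \cite{JT}. The primitive $f_L$ is proper and bounded above, and the projection of $L$ to $N$ is precompact. The Legendrian boundary of $L$ is the conormal of $Z$, which is smooth. The level sets of $f_L$ near $-\infty$ give the conormals of the tubes $\{\rho = \text{const}\}$, which are pairwise disjoint, as required in \cite[Assumption 3.7]{JT}. The remaining hypotheses are tameness and general position of the wavefront. We take the metric to be analytic, and arrange them by a small compactly supported Hamiltonian isotopy. The conclusions are carried back along the isotopy by \cite{GKS}.

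We call $\cF \in \Sh^0_L$ \emph{simple} if the stalks of $\mumon(\cF)$ are invertible. Simple sheaves exist and are essentially unique in two situations.
\begin{itemize}
\item If $L$ is contractible, then $\Gamma(L,\Brane_L)$ is the category of $\bk$-modules. There is a simple sheaf, unique up to tensoring with an invertible module, and its endomorphisms are $\bk$.
\item If $\bk = \bF_2$, the invertible modules are the shifts of $\bk$, and they have no nontrivial automorphisms. So $\Brane_L$ is classified by an element of $H^1(L;\bZ)$. When this element vanishes there is a simple sheaf, unique up to shift.
\end{itemize}

\subsection{Reading the sheaf off the horn}
\label{sec:horn}
Let $\cF$ be simple and put $F = \proj_* \cF$. The singular support of $\cF$ lies in $\{\tau \leq 0\}$. So for every open $U \subset N$ and every $t_0$, the restriction map
\[
\Gamma(U \times \bR,\cF) \to \Gamma(U \times (-\infty,t_0),\cF)
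\]
is an isomorphism. Take $t_0 \ll 0$. On $N \times (-\infty,t_0)$ the sheaf $\cF$ is locally constant on the inside of the horn. It is also locally constant on the complement of the inside, by the sign of $\tau$. It follows that $F$ is obtained from any slice $\cF|_{N \times \{t\}}$ with $t < t_0$, by collapsing the tube $\{\rho \leq c/|t|\}$ onto $Z$. In particular, $F$ is locally constant on $Z$ and on $N - Z$, and its formation commutes with change of coefficients.

\begin{lemma*}
\leavevmode
\begin{enumerate}
\item Let $y \in N - Z$, and suppose that $T^*_yN$ is transverse to $L$. Then $F_y$ is an iterated extension of invertible modules, one for each point of $L \cap T_y^*N$. In particular $F_y = 0$ if $y$ is not in the projection of $L$.
\item If $Z$ is a point, the microlocal stalk of $F$ at $Z$ is invertible.
\end{enumerate}
\end{lemma*}

\begin{proof}
(1) The restriction of $\cF$ to $\{y\} \times \bR$ is zero for $t \gg 0$ and has stalk $F_y$ for $t \ll 0$. It is locally constant except at the points of the wavefront. There it changes by one invertible module for each point of $L \cap T^*_yN$, as in \cite[\S 7.5]{KS}.

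(2) Let $V$ and $I$ be the stalks of $\cF$ outside and inside the horn. Since $\cF$ is simple, the fiber of the generization map $V \to I$ is invertible. The microlocal stalk of $F$ is the fiber of $F_Z \to V$. This is the compactly supported cohomology of the slice of $\cF$ over a closed $n$-disc with one boundary point removed. The open disc contributes $I[-n]$ and the punctured boundary contributes $V[1-n]$. The result is the fiber of $V \to I$, shifted by $[1-n]$.
\end{proof}

\subsection{Making horns}
\label{sec:making}
Choose a smooth function of $|\xi|$ on $T^*M$ that equals $2\sqrt{|\xi|}$ for $|\xi| \geq 1$. Let $h^a$ be its Hamiltonian flow at time $a > 0$. We choose the sign so that, for $|\xi| \geq 1$, the map $h^a$ follows the geodesic flow forward through a distance $a/\sqrt{|\xi|}$. For $|\xi| \gg 0$, it has the generating function $-a^2/\dist(y,x)$.

Since $n \geq 2$, we have $H^1_c(T^*M;\bR) = 0$. So every $\varphi \in \Symp_c(T^*M)$ is exact, and every isotopy in $\Symp_c(T^*M)$ is Hamiltonian. We obtain two kinds of Lagrangians with horns.
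\begin{itemize}
\item If $D$ is a nearby fiber at $x$, then $h^a(D)$ has a horn along $x$.
\item If $f = h^a\varphi$, then the graph
\[
L_f = \{(f(p),-p) \mid p \in T^*M\} \subset T^*M \times T^*M
\]
has a horn along $\Delta$. Here $-p$ means that the covector is negated.
\end{itemize}

The sheaves on $N$ that we get from these Lagrangians do not depend on $a$. To see this, dilate the cotangent fibers by a factor $\lambda > 0$. This turns $h^a(D)$ into $h^{a\sqrt{\lambda}}(D')$, and $h^a\varphi$ into $h^{a\sqrt{\lambda}}\varphi'$. As $\lambda$ moves away from $1$, the disc $D'$ and the map $\varphi'$ move by compactly supported isotopies starting at $D$ and $\varphi$. The effect of the dilation on $\Sh^0_L$ is to rescale $t$, which does not change $\proj_*$.

\subsection{Proof of Theorem B}
\label{sec:proofB}
Let $L = h^a(D)$, and let $\cF$ be a simple sheaf of spectra for $L$. We define $F_D = \proj_*\cF$, where $\cF$ is shifted so that the microlocal stalk of $F_D$ is $\bS$.

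Let $p:\tM \to M$ be the covering map. As $L$ is contractible, it lifts to a Lagrangian $\widetilde{L} \subset T^*\tM$ with a horn along a single point $\tilde x$ over $x$. Let $\widetilde{\cF}$ be a simple sheaf for $\widetilde{L}$, and put $\widetilde{F} = \proj_* \widetilde{\cF}$.

The sheaf $\widetilde{\cF}$ vanishes over the complement of the closure of the projection of $\widetilde{L}$, and that closure is compact. So $p \times 1_{\bR}$ is proper on the support of $\widetilde{\cF}$. It is also a local diffeomorphism, and it carries $\widetilde{L}$ bijectively to $L$. Therefore $(p \times 1_{\bR})_* \widetilde{\cF}$ is a simple object of $\Sh^0_L$. By uniqueness it is $\cF$, after a shift. Thus
\begin{equation}
\label{eq:push}
F_D \cong p_* \widetilde{F}.
\end{equation}

By \S\ref{sec:horn}, the sheaf $\widetilde{F}$ has compact support and is locally constant away from $\tilde x$. Its stalks are finite spectra, and its microlocal stalk is $\bS$. For every field $\bk$, the sheaf $\widetilde{F} \otimes \bk$ comes from a simple sheaf on $\tM \times \bR$, so its endomorphisms are $\bk$ by \S\ref{sec:JT}. Hence Proposition \ref{prop:integral} applies to $\widetilde{F} \otimes \bZ$.

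Together with \eqref{eq:push}, this gives the first assertion of the theorem and part (2). If $s = 0$, the generic stalk of $\widetilde{F}$ is a finite spectrum with no integral homology, so it is zero. Then $\widetilde{F} \cong \bS_{\tilde x}$ and $F_D \cong \bS_x$. \qed

\medskip
We record one more consequence of \eqref{eq:push} and \S\ref{sec:onesided}. For each field $\bk$,
\begin{equation}
\label{eq:modloc}
\text{there is a map between $F_D \otimes \bk$ and $\bk_x$ whose cone is a local system.}
\end{equation}
The map may go in either direction.

\subsection{Proof of Corollary C}
Keep the notation of \S\ref{sec:proofB}, and let $\pi:L \to M$ be the projection. Let $\cV$ be a local system of spectra on $M$, of any rank, and let $E$ be its stalk at $x$. We claim that the pullback of $\cV$ along $\delta(D):S^n \to M$ is constant.

The local system $\pi^*\cV$ has a trivialization over all of $L$, since $L$ is contractible. It has a second trivialization over the end $S^{n-1} \times (-\infty,t_0)$ of $L$, since that end projects into a small ball $U$ around $x$. The two trivializations differ by a map
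\[
\theta:S^{n-1} \to \mathrm{Aut}(E),
\]
which is the clutching function of $\delta(D)^*\cV$.

Microlocal monodromy is defined locally on $M \times \bR$, so it commutes with tensoring by local systems:
\[
\mumon(\cF \otimes \proj^*\cV) \cong \mumon(\cF) \otimes \pi^*\cV.
\]
As $\mumon$ is an equivalence, the first trivialization lifts to an isomorphism
\[
\cF \otimes \proj^*\cV \cong \cF \otimes E.
\]
Restrict it to $U \times (-\infty,t_0)$, and trivialize $\cV$ over $U$. We obtain an automorphism of $\cF \otimes E$ on this region, whose microlocal monodromy is $\theta$.

Now use the hypothesis $s(D) = 0$. By Theorem B, the stalk of $\cF$ outside the horn is zero. So on $U \times (-\infty,t_0)$, the sheaf $\cF$ is the extension by zero of a constant sheaf, with invertible stalk, on the inside of the horn. The inside is contractible. Every automorphism of $\cF \otimes E$ on this region is therefore induced by a single automorphism of $E$. Hence $\theta$ is homotopic to a constant, and the claim follows.

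Take $\cV$ to be the fiberwise suspension spectrum of the path fibration, so that $E = \Sigma^\infty_+ \Omega M$. Evaluating $\theta$ on the constant loop gives the composite
\[
S^{n-1} \to \Omega M \to \Omega^\infty \Sigma^\infty_+ \Omega M,
\]
where the first map is adjoint to $\delta(D)$. So this adjoint is stably null-homotopic.

The class $\delta(D)$ is the suspension of its adjoint followed by the evaluation map $\Sigma \Omega M \to M$, so it is stably trivial too. Finally, the rational Hurewicz map of a connected loop space is injective, by the Cartan--Serre theorem. Applied to the identity component of $\Omega M$, this shows that $\delta(D)$ has finite order. \qed

\subsection{Kernels}
\label{sec:kernels}
In this subsection and the next, $\bk = \bF_2$. For a kernel $K$ on $M \times M$ we use the convention
\[
K \circ G = \proj_{1,!}(K \otimes \proj_2^*G),
\]
so that $K \circ \bk_x$ is the restriction of $K$ to $M \times \{x\}$.

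Let $f = h^a \varphi$. The class of $\Brane_{L_f}$ in $H^1(L_f;\bZ)$ vanishes on the end of $L_f$, because the constant sheaf on the inside of the horn is simple there. The inclusion of the end is homotopy equivalent to $S^*M \to M$, which is injective on $H^1$ because $n \geq 2$. So the class vanishes. There is thus a simple sheaf $\cK_f$ on $M \times M \times \bR$, unique up to shift. We define
\[
K_\varphi = \proj_* \cK_f.
\]

By \S\ref{sec:JT} and \S\ref{sec:making}, this kernel depends only on the isotopy class of $\varphi$. By \S\ref{sec:horn}, it is locally constant on $\Delta$ and on the complement of $\Delta$. In particular, $K_\varphi \circ {}$ carries local systems to local systems.

The Lagrangian $L_f$ is transverse to $T^*M \times T^*_xM$. So the restriction of $\cK_f$ to $M \times \{x\} \times \bR$ is a simple sheaf for $f(T_x^*M)$; see \cite[\S 7.5]{KS} or \cite[\S 3.20]{JT}. We can therefore fix the shift of $\cK_f$ by requiring that
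\begin{equation}
\label{eq:slice}
K_\varphi \circ \bk_x \cong F_{\varphi(T^*_xM)} \otimes \bk
\end{equation}
for one point $x$. Then \eqref{eq:slice} holds for every $x$, since $M$ is connected.

\subsection{Composition}
\label{sec:composition}

\begin{lemma*}
$K_{\varphi\psi} \cong K_\varphi \circ K_\psi$.
\end{lemma*}

\begin{proof}
Put $f = h^a\varphi$ and $g = h^b\psi$. Then
\[
fg = h^{a+b}(h^{-b}\varphi h^b)\psi,
\]
and $h^{-b}\varphi h^b$ is isotopic to $\varphi$ in $\Symp_c(T^*M)$. So a simple sheaf for $L_{fg}$ pushes forward to $K_{\varphi\psi}$, up to shift. We will construct such a sheaf by convolution.

On $M^3 \times \bR^2$, with coordinates $(z,y,x,t_1,t_2)$, consider the sheaf
\[
\mathcal{G} = \cK_f(z,y,t_1) \otimes \cK_g(y,x,t_2).
\]
Let $\sigma$ be the map to $(z,x,t_1+t_2)$. Both $t_1$ and $t_2$ are bounded above on the support of $\mathcal{G}$, so $\sigma$ is proper on that support. Every nonzero covector in the singular support of the first factor has $\tau_1 < 0$ and $\tau_2 = 0$. For the second factor it has $\tau_1 = 0$ and $\tau_2 < 0$. So the tensor product is noncharacteristic.

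The estimates \cite[Prop.~5.4.14 and 5.4.4]{KS} now apply. A covector in the singular support of $\mathcal{G}$ contributes to that of $\sigma_*\mathcal{G}$ only if $\tau_1 = \tau_2$ and its $y$-component is zero. These conditions describe the composition of the two graphs, so $\sigma_* \mathcal{G} \in \Sh^0_{L_{fg}}$. The composition of two graphs is transverse, and each of its points has a unique preimage. Hence $\sigma_*\mathcal{G}$ is simple, by \cite[\S 7.5]{KS}.

Next we compute $\proj_*\sigma_*\mathcal{G}$, by pushing $\mathcal{G}$ forward along $t_1$, then $t_2$, then $y$. As in \S\ref{sec:horn}, the first pushforward depends only on the region $t_1 \ll 0$. In that region, $\cK_f$ is locally constant away from the diagonal. Near the diagonal, in the coordinates $(y,\exp_y^{-1}z,t_1)$, the horn is independent of $y$. So locally in $y$, the sheaf $\cK_f$ is pulled back from the last two of these coordinates, and $\mathcal{G}$ is an external tensor product. By the K\"unneth formula for constructible sheaves, the pushforward along $t_1$ is
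\[
K_\varphi(z,y) \otimes \cK_g(y,x,t_2).
\]
The same argument, in the coordinates $(y,\exp_y^{-1}x,t_2)$, handles the pushforward along $t_2$. We obtain $\proj_*\sigma_*\mathcal{G} \cong K_\varphi \circ K_\psi$.

This proves the lemma up to a shift. To determine the shift, apply $K_\varphi \circ {}$ to the map \eqref{eq:modloc} between $K_\psi \circ \bk_x$ and $\bk_x$. The cone is still a local system. So $K_\varphi \circ K_\psi \circ \bk_x$ has the same microlocal stalk as $K_\varphi \circ \bk_x$, namely $\bk$ in degree zero. This is the normalization \eqref{eq:slice}.
\end{proof}

\subsection{Proof of Theorem A}
\label{sec:proofA}
Write $\bk = \bF_2$. The pushforward $\bk_M \circ K_\varphi = \proj_{2,!}K_\varphi$ is a local system on $M$. By \eqref{eq:slice} and Theorem B, its stalk at $x$ is $\bk[-s]$, where $s = s(\varphi(T^*_xM))$. So this integer is independent of $x$, and we call it $s(\varphi)$. A local system of rank one over $\bF_2$ is constant, so
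\[
\bk_M \circ K_\varphi \cong \bk_M[-s(\varphi)].
\]
By \S\ref{sec:composition}, it follows that $s(\varphi\psi) = s(\varphi) + s(\psi)$.

Suppose that $s(\varphi) = 0$. By Theorem B, $K_\varphi \circ \bk_x \cong \bk_x$ for every $x$. So $K_\varphi$ is a local system of rank one on $\Delta$, in degree zero, and hence $K_\varphi \cong \bk_\Delta$. This applies in particular to the identity map, since $s$ is a homomorphism. By \S\ref{sec:composition}, every $K_\varphi$ is then invertible, with inverse $K_{\varphi^{-1}}$.

Part (1) follows by applying this to $\varphi\psi^{-1}$. Part (2), and the divisibility in part (3), follow from Theorem B.

Now let $M$ be $S^n$ or $\bR P^n$ with its round metric, and let $\varphi$ be the Dehn twist. It moves each covector along its geodesic through a distance that decreases from $\pi$ to $0$ as $|\xi|$ increases. So the lift of $\varphi(T_x^*M)$ to $T^*S^n$ meets a general fiber transversally in exactly one point. The same holds after applying $h^a$ for small $a$.

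By \S\ref{sec:horn}, the generic stalk of $\widetilde{F} \otimes \bQ$ is one-dimensional. Proposition \ref{prop:field} then gives $s(\varphi) \neq 0$ and $b_0 + \cdots + b_{|s|-1} \leq 1$. For $\Omega S^n$ we have $b_0 = b_{n-1} = 1$, so $|s(\varphi)| \leq n-1$. As $n-1$ divides $s(\varphi)$, we conclude that $s(\varphi) = \pm(n-1)$. \qed

\medskip
Finally, we justify the assertion in \S\ref{intro:coefficients}. Suppose that $s(\varphi) = 0$, and let $\cK$ be a simple sheaf for $L_f$ over any commutative ring spectrum. Its restriction to $M \times \{x\} \times \bR$ is a simple sheaf for a disc. By uniqueness, the restriction of $\proj_*\cK$ to $M \times \{x\}$ is the tensor product of $F_{\varphi(T_x^*M)} \cong \bS_x$ with an invertible module. So $\proj_*\cK$ is an invertible local system on $\Delta$.

\subsection{Proof of Corollary D}
The kernel of a concatenation of isotopies is the composite of their kernels. So it suffices to treat a loop $\gamma_t$, $t \in [0,1]$, of contactomorphisms. Let $K_t$ be its family of kernels over $\bZ$.

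Lift the loop to an isotopy of $S^*\tM$, with kernels $\widetilde{K}_t$. The lifted isotopy ends at a deck transformation. Fix $\tilde x \in \tM$ over $x \in M$, and put
\[
G = \widetilde{K}_1 \circ \bZ_{\tilde x}.
\]
We use the following properties of these kernels from \cite{GKS}. They are invertible over any coefficient ring, and they are simple along their singular support. They move singular supports by the isotopy. They preserve compact supports and compactly supported cohomology, and they are determined uniquely by the isotopy.

It follows that $G$ has compact support, and that it is locally constant away from a single point over $x$. Its microlocal stalk there is a shift of $\bZ$, and the endomorphisms of $G \otimes \bk$ are $\bk$ for every field $\bk$. Its stalks are perfect. Indeed, for generic $y$, the stalk of $\widetilde{K}_t \circ \bZ_{\tilde x}$ at $y$ is zero at $t = 0$, and it changes by a shift of $\bZ$ at finitely many times.

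Since $M$ is not a Bott--Samelson manifold, Proposition \ref{prop:integral} shows that $G$ is a shift of a skyscraper with stalk $\bZ$. The shift is zero, because $\Gamma_c(\tM,G) \cong \bZ$. By uniqueness,
\[
K_1 \circ \bZ_x \cong p_* G \cong \bZ_x.
\]
This holds for every $x$, and the singular support of $K_1$ lies in the union of $T^*_\Delta(M \times M)$ and the zero section. So $K_1$ is a local system of rank one on $\Delta$, in degree zero. Its reduction modulo $2$ is the identity kernel. \qed

\end{document}
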